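# Shifted primes with exactly $k$ prime factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge 9$ there are infinitely many primes $p$ such that $p+2$ is a product of exactly $k$ distinct primes. The number of such $p\le x$ has the conjectured order $x(\log\log x)^{k-1}/(\log x)^2$. As $x\to\infty$ it agrees with the Hardy–Littlewood prediction up to a factor $1+O(e^{-k/5})$. The same holds for every nonzero even shift. The main tool is a Type II estimate that saves almost half a power of $\log x$ for each small prime factor. We prove it with the matrix Chernoff inequality.

## 1. Introduction

Because of the parity problem, sieve theorems about almost primes near primes leave something unspecified. Chen [C] proved that $p+2$ has one or two prime factors infinitely often, without determining which. Goldston, Graham, Pintz and Yıldırım [G1] found infinitely many pairs of products of two primes at distance at most 6, without determining the distance. Sono [S] used the Maynard–Tao sieve to find larger clusters of primes and products of two primes (see also [Z]). The paper [G2] prescribes any common value at least 5 for $\Omega(n)$ and $\Omega(n+2)$, but stresses that its method cannot do this for $\Omega(p+2)$.

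The underlying question is whether one can fix both the shift $h$ and the number of prime factors of $p+h$. The best previous results known to me are the following.

* Timofeev [Ti] proved an upper bound of the conjectured order for the number of $p\le x$ with $\omega(p+2)=k$, and a lower bound of that order for the number with $\omega(p+2)\in\{k,k+1\}$. See [F, §1.2].
* In 2026 OpenAI [O1] showed that $\mu(p-1)=1$ infinitely often, and Lü, Wang and Wu [LWW] showed that $\sum_{p\le x}\mu(p+2)=o(\pi(x))$. See [X1, X2] for related later work.

The two 2026 theorems break the parity barrier but do not fix the number of prime factors. To my knowledge, there was no specified $k$ for which $\Omega(p+2)=k$ was known to hold infinitely often.

Fix an integer $h\neq0$. Put $\varpi=1$ if $h$ is even and $\varpi=2$ if $h$ is odd. Let $\pi_k(x)$ count the primes $p\le x$ for which $(p+h)/\varpi$ is a product of exactly $k$ distinct odd primes. The Hardy–Littlewood heuristic predicts $\pi_k(x)\sim\mathcal M_k(x)$, where
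$$
\mathcal M_k(x)=\frac{\mathfrak S}{\varpi}\,\frac{x(\log\log x)^{k-1}}{(k-1)!\,(\log x)^2},\qquad
\mathfrak S=2\prod_{p>2}\Big(1-\frac1{(p-1)^2}\Big)\prod_{p\mid h,\ p>2}\frac{p-1}{p-2}.
$$

**Theorem 1.**

1. For every $k\ge9$ we have $\pi_k(x)\asymp_{h,k}\mathcal M_k(x)$ for all large $x$.
2. The lower and upper limits of $\pi_k(x)/\mathcal M_k(x)$ as $x\to\infty$ are both $1+O_h(e^{-k/5})$.

The cases $k\le8$ are not reached here. For $h=2$, the case $k=1$ would give the twin prime conjecture.

### The Type II estimate

Throughout, $x$ is large, $L=\log x$, and $n\sim N$ means $N<n\le2N$. An integer is *rough* if it has no prime factor up to $z=\exp(L/(\log L)^2)$.

Fix an integer $J\ge3$ and $0<c\le1/4$. Take real numbers $P_1,\dots,P_J,P$ with
$$
P_1\ge e^{(\log L)^3},\qquad P_{j+1}\ge2P_j,\qquad A:=P_1\cdots P_J,\qquad A^{1000}\le P\le e^{L^c}. \tag{1}
$$
Let $\mathcal S$ be the set of products $p_1\cdots p_J$ of primes $p_j\sim P_j$, and let $\mathcal P$ be the set of primes $p\sim P$. Put $\mathcal A=\mathcal P\mathcal S$ and $R=PA$.

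**Theorem 2.** Let $M,N\ge x^{1/10}$ and $x/100\le MN\le100x$. Let $\alpha,\beta$ be bounded by 1 and supported on rough $m\sim M$ and rough $n\sim N$ respectively. Suppose that for every $B$,
$$
\sum_m\alpha_m\chi(m)m^{iu}\ll_B ML^{-B}\qquad(\chi \bmod q,\ q\le L^B,\ |u|\le x^2). \tag{2}
$$
Then, with $\gamma=J(\tfrac12-c)-\tfrac14$, we have for every $B$
$$
\sum_{d\ge1}\Big|\sum_{a\in\mathcal A}(\alpha*\beta)(ad-h)\Big|^2\ll|\mathcal A|\,L^{-\gamma}\|\alpha\|_2^2\|\beta\|_2^2+RxL^{-B}.
$$

### Method and credit

The framework comes from OpenAI's work on shifted primes (see [O1, O2]) and from [LWW]. One passes to a determinant equation, removes major arcs and exceptional vertices, multiplies by auxiliary primes ("padding"), and estimates a high trace. It descends from work of Tao [Ta], Helfgott and Radziwiłł [HR], and Pilatte [P]. Our major arcs follow the method of Matomäki and Radziwiłł [MR]. No result of the 2026 preprints is assumed.

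The new step is to use one prime $p\sim P$ that is much larger than the other factors of $a$ and is not padded. Its size lets us treat all the padded primes deterministically, by lattice point counting. The remaining randomness consists of independent choices of blocks of a fixed matrix. Matrix Chernoff bounds and decoupling, as used for random submatrices in [RV, Tr1], then replace the combinatorial analysis of closed walks. This permits almost $\log x$ padding primes of each size when $c$ is small, and gives the explicit exponent $\gamma$.

## 2. Standard tools

Implied constants may depend on $h,J,c,k,B$ and on the constants in (2). We write $e(t)=e^{2\pi it}$. For a real number, $\|\cdot\|$ is the distance to $\mathbb Z$; for a matrix it is the operator norm.

We use the Bombieri–Vinogradov theorem, the fundamental lemma, upper bound sieves, and the mean value and Halász–Montgomery inequalities for Dirichlet polynomials; see [IK]. We also use the following.

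**Schur's test.** $\|G\|^2$ is at most the largest absolute row sum of $G$ times its largest absolute column sum.

**Matrix Chernoff** [Tr2, Theorem 1.1]. Let $X_i$ be independent positive semidefinite matrices of dimension at most $e^\ell$, with $\ell\ge 1$ and $\|X_i\|\le b$. Then $\mathbb P(\|\sum X_i\|\ge u)\le e^{\ell-u/b}$ for $u\ge e^2\|\sum\mathbb EX_i\|$. Hence
$$
\Big(\mathbb E\Big\|\sum X_i\Big\|^\ell\Big)^{1/\ell}\ll\Big\|\sum\mathbb EX_i\Big\|+\ell b. \tag{3}
$$

**Plane lattices.** A lattice of covolume $v$ has a reduced basis, for which $|e_1||e_2|\asymp v$ and $|y_1e_1+y_2e_2|\asymp|y_1||e_1|+|y_2||e_2|$. If its shortest nonzero vector has length $\lambda$, a disc of radius $\rho$ contains $O(\rho^2/v+\rho/\lambda+1)$ lattice points. A symmetric convex set of area $O(v)$ contains $O(1)$ primitive lattice points.

**Incomplete Kloosterman sums.** By Weil's bound and completion,
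$$
\sum_{n\sim N,\ (n,q)=1}e(j\bar n/q)\ll_\varepsilon(1+N/q)\,q^{1/2+\varepsilon}(j,q)^{1/2}. \tag{4}
$$

**Möbius cancellation.** For $x^{1/10}\le y\le 4x$, an interval $I\subset[y,2y]$, a character $\chi$ of modulus at most $L^B$, and $|u|\le x^3$,
$$
\sum_{m\in I,\ m\text{ rough}}\mu(m)\chi(m)m^{iu}\ll_B yL^{-B}. \tag{5}
$$
Without the roughness condition, and for $y\ge x^{1/20}$, this is a standard consequence of the Vinogradov–Korobov region and Siegel's theorem [MSTT, Lemma 3.9]. To insert roughness, write $\mu1_{\rm rough}=\mu*1_{z\text{-smooth}}$, as in [LWW]. Apply the standard bound for each smooth factor $d\le\sqrt y$. By Rankin's trick the larger $d$ contribute $O(yL\exp(-\log y/(2\log z)))$, which is acceptable.

## 3. First reductions for Theorem 2

Call a quantity *negligible* if it is $O_B(RxL^{-B})$ for every $B$. We use often that $A$ exceeds every fixed power of $L$ and that $A\le P^{1/1000}$.

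Put $Q=L^{4J}$. Fix a smooth even $\phi\ge0$ supported in $[-1,1]$ with integral 1. With $c_q$ the Ramanujan sum, define for $t\in\mathbb Z$
$$
\nu(t)=\frac QR\,\phi\Big(\frac{Qt}R\Big)\sum_{q\le Q}c_q(t),\qquad\kappa(t)=1_{t=0}-\nu(t).
$$
Then $\nu(t)\ll Q^3/R$. The function $\kappa$ is real, even, bounded by 1 and supported in $|t|\le R$.

Write $\kappa(t)=\int_0^1\hat\kappa(\theta)e(t\theta)\,d\theta$. By Poisson summation, $\hat\kappa(\theta)=1-\sum_\rho\hat\phi(R(\theta-\rho)/Q)$, where $\rho$ runs over the rationals of denominator at most $Q$. These are $Q^{-2}$-separated, so
$$
\hat\kappa(\theta)\ll1,\qquad\hat\kappa(r/q+\eta)\ll\frac{1+R|\eta|}Q\quad(q\le Q). \tag{6}
$$

Let $g=\alpha*\beta$ and $t=a(n_1+h)-b(n_2+h)$.

**Lemma 3.** The left side of Theorem 2 differs negligibly from
$$
\mathfrak B=\sum_{\substack{a,b\in\mathcal A\\(a,b)=1}}\ \sum_{n_1,n_2}g(n_1)\overline{g(n_2)}\,\kappa(t).
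$$

*Proof.* Expanding the square gives $\sum_{a,b,d}g(bd-h)\overline{g(ad-h)}$. When $(a,b)=1$, the sum over $d$ is the sum of $g(n_1)\overline{g(n_2)}$ over $t=0$.

There are $O(R^2/P_1)$ pairs with $(a,b)>1$. Each has $O(x/R)$ relevant values of $d$, and $O(x)$ relevant pairs $(n_1,n_2)$ with $|t|\le R$. Also $|g|\le\exp(O((\log L)^2))$, since $g$ is supported on rough numbers. So these pairs contribute negligibly both to the left side of Theorem 2 and to
$$
\mathfrak N=\sum_{a,b\in\mathcal A}\sum_{n_1,n_2}g(n_1)\overline{g(n_2)}\,\nu(t).
$$
It remains to show that $\mathfrak N$ is negligible.

For characters $\chi_1,\chi_2$ of modulus at most $Q$ and any real $u_0$, put
$$
E(u)=\sum_{a\in\mathcal A}\chi_1(a)a^{i(u+u_0)}\sum_ng(n)\chi_2(n)n^{iu}.
$$
Let $I$ be an interval of length $x$. The mean value theorem gives $\int_I|E|^2\ll R^2x^2L^3$. We claim that
$$
\int_I|E|^2\ll_BR^2x^2L^{-B}\qquad\text{if }I\subset[-x^2,x^2]. \tag{7}
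$$

The sum over $a$ has the factor $\sum_{p\sim P}\chi_1(p)p^{i(u+u_0)}$. Where this factor is at most $PL^{-B}$ in modulus, the mean value theorem gives $O(R^2x^2L^{3-2B})$.

Let $\mathcal U\subset I$ be a 1-separated set on which the factor is larger. Apply the discrete mean value theorem to its $j$-th power, with $j=\lceil L/\log P\rceil$. This gives $|\mathcal U|\ll L(2jL^{2B})^j=x^{o(1)}$. Van der Corput's estimates give $\sum_{n\sim N}n^{iv}\ll N/|v|+N^{1-\delta}$ for $1\le|v|\le N^{10}$, with an absolute $\delta>0$. So the Halász–Montgomery inequality gives
$$
\sum_{u\in\mathcal U}\Big|\sum_n\beta_n\chi_2(n)n^{iu}\Big|^2\ll N(NL+|\mathcal U|N^{1-\delta})\ll N^2L .
$$
Bounding the $\alpha$-sum by (2) proves (7).

Now put $y_0=x\log(an_1/bn_2)$, $y_1=\log(a/R)$, $y_2=\log(b/R)$ and $y_3=\log(n_2/x)$. Then
$$
t/R=e^{y_2+y_3}\,x(e^{y_0/x}-1)+h(e^{y_1}-e^{y_2}),
$$
and all $y_j$ are $O(1)$ in every nonzero term of $\mathfrak N$. Insert a fixed smooth cutoff in $y$ and apply Fourier inversion. This gives
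$$
\phi(Qt/R)=\int_{\mathbb R^4}\Phi(\xi)e^{i\xi\cdot y}\,d\xi,\qquad\Phi(\xi)\ll Q^8\prod_j(1+|\xi_j|)^{-2}.
$$
The numbers $a,b,n_1,n_2$ are coprime to every $q\le Q$. So we may expand $c_q(t)$ in characters of these four variables, at a cost $Q^{O(1)}$.

The sum over $a,b,n_1,n_2$ now has modulus $|E_1(x\xi_0)E_2(x\xi_0-\xi_3)|$, with $E_1,E_2$ of the form $E$. Apply Cauchy–Schwarz on each unit interval of $\xi_0$. Use (7) when $|\xi_0|,|\xi_3|\le x/2$, and the mean value bound elsewhere. We get $\mathfrak N\ll Q^{O(1)}RxL^{-B}$ for every $B$. ∎

Hypothesis (2) is not used again, so by symmetry we assume $M\le N$. Write $n_1=mn'$, $n_2=m'n$ and $F(m,n)=\alpha_m\overline{\beta_n}$. Then
$$
\mathfrak B=\sum_{(a,b)=1}\ \sum_{m,n,m',n'}F(m,n)\overline{F(m',n')}\,\kappa\big(t'+h(a-b)\big),\qquad t'=amn'-bm'n .
$$
In a nonzero term $t'\ll R$. Also $t'\ne0$, since otherwise $a$ would divide the rough number $m'n$. So $t'$ has no prime factor above $z$, and therefore $(m,n)=(m',n')=1$.

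For $p\in\mathcal P$ and coprime rough $m,n$, call $(p,m,n)$ *bad* if
$$
\|y\bar n/(pm)\|\le P^{-0.55}\quad\text{for some integer }1\le y\le P^{0.45}.
$$
Let $F_p(m,n)=F(m,n)$ if $(m,n)=1$ and $(p,m,n)$ is not bad, and let $F_p(m,n)=0$ otherwise. Write $a=ps$ and $b=p's'$ with $s,s'\in\mathcal S$. Let $\mathfrak B^*$ be $\mathfrak B$ with $F_p(m,n)\overline{F_{p'}(m',n')}$ in place of $F(m,n)\overline{F(m',n')}$.

**Lemma 4.** $\mathfrak B-\mathfrak B^*$ is negligible.

*Proof.* By symmetry it suffices to treat the terms with $(p,m,n)$ bad. Fix $a,b,m,t',y$, and put $\xi=\overline{bn}/(am)\bmod 1$. The equation $amn'-bm'n=t'$ gives $m'\equiv-t'\,\overline{bn}\pmod{am}$. So $n$ determines $m'$ and $n'$, and
$$
\|t'\xi\|\le2/a,\qquad\|ysb\,\xi\|\le P^{-0.55}.
$$
The first condition is invariant under $\xi\mapsto\xi+1/t'$. Along each orbit, $ysb\,\xi$ runs uniformly over $|t'|/(t',ysb)$ equally spaced points. So the two conditions define a union of $O(R^2)$ arcs of total measure
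$$
\ll\frac1R\Big(P^{-0.55}+\frac{(t',ysb)}{|t'|}\Big).
$$
By (4) and the Erdős–Turán inequality, an arc $I$ contains $\xi$ for at most $N|I|+O(NM^{-1/4})$ values $n\sim N$. Summing over $m$, the total is
$$
\ll\frac xR\sum_{(a,b)=1}\ \sum_{y\le P^{0.45}}\ \sum_{t'\ne0}\big|\kappa(t'+h(a-b))\big|\Big(P^{-0.55}+\frac{(t',ysb)}{|t'|}\Big).
$$
The term $P^{-0.55}$ contributes $O(xRQ^3P^{-0.1})$. For $t'=h(b-a)$ we have $(t',ysb)\le|h|ys$, so the second term contributes $O(xRLP^{-0.1})$. For the other $t'$, use $|\kappa|\ll Q^3/R$ and $\sum_{0<|t'|\ll R}(t',ysb)/|t'|\le P^{o(1)}$, which gives $O(xP^{1/2})$. ∎

## 4. The padded matrix

Put
$$
K=\lceil L^{1-2c}/(\log L)^2\rceil,\qquad\Delta=K^J,\qquad\ell=\lceil L^{1-c}/\log L\rceil .
$$
Then
$$
\ell^{3/2}\le\Delta\le Q^{1/4},\qquad\ell^{1/4}\Delta^{-1/2}\ll L^{-\gamma},\qquad R^\ell=x^{o(1)}. \tag{8}
$$

Let $\mathcal D_K$ be the set of products of exactly $K$ primes from each interval $(P_j,2P_j]$, repetitions allowed. Counting multisets gives $|\mathcal D_K|\ll|\mathcal D_{K-1}||\mathcal S|/\Delta$. Each element of $\mathcal D_K$ has at most $\Delta$ factorizations $Ds$ with $s\in\mathcal S$, and the corresponding $D$ lie in $O(1)$ dyadic ranges. Hence some nonempty dyadic piece $\mathcal D=\mathcal D_{K-1}\cap(D_0,2D_0]$ satisfies
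$$
|\mathcal D\mathcal S|\ll|\mathcal D||\mathcal S|/\Delta .
$$
Put $Z=D_0R$. Then $\log Z\ll KL^c=o(\ell)$.

A *label* is a triple $\mathbf x=(S,p,w)$ with $S\in\mathcal D\mathcal S$, $p\in\mathcal P$ and $w\in\mathbb Z^2$ primitive. Define
$$
\mathbf T(\mathbf x,\mathbf x')=\kappa\Big(\frac{\det(w,w')}D+h(ps-p's')\Big)
$$
if $S=Ds$ and $S'=Ds'$ with $D\in\mathcal D$, $s,s'\in\mathcal S$, $(ps,p's')=1$ and $D\mid\det(w,w')$. Otherwise put $\mathbf T(\mathbf x,\mathbf x')=0$. Here $D=(S,S')$ is unique.

The matrix $\mathbf T$ is real, symmetric and invariant under $\mathrm{SL}_2(\mathbb Z)$. Its nonzero entries have $\det(w,w')\ll Z$. We write $\mathbf T[\mathcal X]$ for its restriction to a set $\mathcal X$ of labels.

Call $\mathcal X$ *regular* if $|\mathcal X|\le e^\ell$ and each $(S,p,w)\in\mathcal X$ has a linear form $\tau$ on $\mathbb R^2$ such that:

* **(R1)** $1/2\le\tau(w')\le2^{J+4}$ for every $(S',p',w')\in\mathcal X$.
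* **(R2)** No nonzero $e\in\mathbb Z^2$ satisfies $S\mid\det(w,e)$, $|\det(w,e)|\le SP^{0.45}$ and $|\tau(e)|\le P^{-0.55}$.

For $\mathbf v=(v_0,v_1)\in\mathbb Z^2$, call a label *present* if $Sp\mid\mathbf v\cdot w$ and $\gcd(v_0,v_1,Sp)=1$. Let $\mathbf T_{\mathbf v}$ be the restriction of $\mathbf T$ to the present labels of $\mathcal X$.

**Proposition 5.** Let $\mathcal X$ be regular, and let $\mathbf v$ be uniformly random modulo the least common multiple of all the numbers $Sp$. Then
$$
\big(\mathbb E\|\mathbf T_{\mathbf v}\|^{2\ell}\big)^{1/\ell}\ll\Delta\sqrt\ell .
$$

We prove this in §5.

### Proof of Theorem 2

Define $f(S,p,(Spm,n))=F_p(m,n)$, and let $f$ vanish on all other labels. The vector $(Spm,n)$ is primitive whenever $F_p(m,n)\ne0$. From the definitions,
$$
\langle\mathbf Tf,f\rangle=|\mathcal D|\,\mathfrak B^*,\qquad\|f\|_2^2\ll|\mathcal D||\mathcal A|\Delta^{-1}\|\alpha\|_2^2\|\beta\|_2^2 .
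$$
By (8) and Lemmas 3 and 4, it suffices to prove
$$
\langle\mathbf Tf,f\rangle\ll\Delta^{1/2}\ell^{1/4}\|f\|_2^2+x. \tag{9}
$$

Put $V=ZM$ and $\tau(e_1,e_2)=e_1/V$. On the support of $f$ we have $1<\tau(w)\le2^{J+3}$.

Condition (R2) also holds there. Suppose that $e\neq 0$ and $\det(w,e)=Sy$ with $|y|\le P^{0.45}$. If $y=0$, then $e$ is a multiple of $w$ and $|\tau(e)|>1$. Otherwise $S\mid e_1$ and $e_1/S\equiv-y\bar n\pmod{pm}$. Hence $|\tau(e)|\ge\|y\bar n/(pm)\|>P^{-0.55}$.

*Windows.* If two labels in the support of $f$ are joined by a nonzero entry, their slopes $w_2/w_1$ differ by at most $\eta=CZ/V^2$, for a suitable constant $C$. Let $\mathcal W_j$ be the part of the support with slope in $[j\eta,(j+1)\eta)$. Put $\mathcal W_j^+=\mathcal W_{j-1}\cup\mathcal W_j\cup\mathcal W_{j+1}$. Then
$$
|\langle\mathbf Tf,f\rangle|\le\sum_{j:\ \mathcal W_j\neq\emptyset}\big\|\mathbf T[\mathcal W_j^+]\big\|\ \big\|f1_{\mathcal W_j^+}\big\|_2^2. \tag{10}
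$$

For each such $j$, choose the vector $(v_0,u_0)$ of some label in $\mathcal W_j$. Choose $(v_1,u_1)$ with $v_0u_1-u_0v_1=1$ and $1\le v_1\le v_0$, and put $\mathbf v_j=(v_0,v_1)$. This pair determines $u_0$ modulo $v_0$, and $u_0\sim N$. So at most $2N/M$ indices $j$ share the same $\mathbf v_j$.

Write the vectors of $\mathcal W_j^+$ in this basis, as $w=i_0(v_0,u_0)+i_1(v_1,u_1)$. Then $i_1=\det((v_0,u_0),w)\ll Z$ and $i_0=(w_1-i_1v_1)/v_0\ll Z$. Let $\mathcal X_j$ be the set of the resulting labels $(S,p,(i_0,i_1))$. Then $\mathbf T[\mathcal X_j]=\mathbf T[\mathcal W_j^+]$. Since $w_1=\mathbf v_j\cdot(i_0,i_1)$, every label of $\mathcal X_j$ is present for $\mathbf v_j$.

*Comparison with the random model.* Cover $[1,2^{J+3}V]^2$ by $O(V)$ disjoint squares of side $\lfloor\sqrt V\rfloor$. Fix one square, and let $\mathcal X$ be the union of the $\mathcal X_j$ with $\mathbf v_j$ in it.

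This set is regular. It has $O(Z^3)\le e^\ell$ elements. For a label of $\mathcal X_j$ we use the form $e\mapsto\mathbf v_j\cdot e/V$, for which (R2) was checked above. Condition (R1) holds because the forms for different $j$ differ by $O(ZV^{-1/2})=o(1)$ on $\mathcal X$.

Keep $\mathcal X$ fixed and let $\mathbf v$ range over all integer points of the square. The trace of $\mathbf T_{\mathbf v}^{2\ell}$ is a sum over closed walks in $\mathcal X$. Each term is a fixed weight of modulus at most 1, times the indicator that all labels of the walk are present.

Each row of $\mathbf T[\mathcal X]$ has at most $R^3$ nonzero entries. Indeed, there are $O(\Delta R^2)$ choices of $D$, $p's'$ and $\det(w,w')$, and then $O(1)$ choices of $w'$ by (R1). So there are at most $e^\ell R^{6\ell}=x^{o(1)}$ walks. Each indicator is periodic in $\mathbf v$ with period at most $ZR^{O(\ell)}=x^{o(1)}$, because $S'\mid Ss'$ at each step. Since $V\ge x^{1/10}$, the average of the trace over the square differs by $o(1)$ from its expectation in the model of Proposition 5.

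We have $\|\mathbf T_{\mathbf v}\|^{2\ell}\le\operatorname{tr}\mathbf T_{\mathbf v}^{2\ell}\le e^\ell\|\mathbf T_{\mathbf v}\|^{2\ell}$. So the average of $\|\mathbf T_{\mathbf v}\|^{2\ell}$ over each square is at most $\lambda^{2\ell}$, for some $\lambda\asymp\Delta^{1/2}\ell^{1/4}$. Since $\mathbf T[\mathcal X_j]$ is a submatrix of $\mathbf T_{\mathbf v_j}$, summing over the squares gives
$$
\sum_j\big\|\mathbf T[\mathcal W_j^+]\big\|^{2\ell}\ll\frac NM\,V^2\lambda^{2\ell}\ll Z^2x\,\lambda^{2\ell}.
$$

In (10), the windows with norm at most $2\lambda$ contribute $O(\lambda\|f\|_2^2)$. Each window has $O(Z^3)$ labels and $|f|\le1$, so the other windows contribute $O(\lambda Z^5x\,4^{-\ell})=O(x)$. This proves (9). ∎

## 5. Proof of Proposition 5

### 5.1. Conditioning on the small primes

Condition on $\mathbf v$ modulo the least common multiple of the numbers $S$. All bounds below are uniform in this residue. Let $\mathcal Y\subset\mathcal X$ consist of the labels with $S\mid\mathbf v\cdot w$ and $\gcd(v_0,v_1,S)=1$. Put $\mathbf H=\mathbf T[\mathcal Y]$, and write $\mathbf H=\mathbf H_0-\mathbf H_1$ according to $\kappa=1_{t=0}-\nu$.

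A *block* is the set of labels of $\mathcal Y$ with a given prime $p$ and with $w\bmod p$ on a given line through the origin of $\mathbb F_p^2$. Let $\Pi_i$ be the coordinate projection onto block $i$. There are $O(P^2)\le e^\ell$ blocks.

The residues $\mathbf v\bmod p$ for $p\in\mathcal P$ are still independent and uniform. Each selects at most one block with prime $p$, and a given block is selected with probability at most $1/P$. Thus $\|\mathbf T_{\mathbf v}\|=\|\Pi\mathbf H\Pi\|$, where $\Pi$ is the sum of the selected projections.

We will use the identity, valid for every linear form $\tau$,
$$
\tau(w)\det(e,e')=\tau(e)\det(w,e')-\tau(e')\det(w,e). \tag{11}
$$

If $n$ divides some $S$ and $\gcd(v_0,v_1,n)=1$, the lattice $\Gamma_n=\{e\in\mathbb Z^2:n\mid\mathbf v\cdot e\}$ has index $n$. Take $(S,p,w)\in\mathcal Y$, its form $\tau$, and a factorization $S=Ds$. Define the *local norm* by
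$$
|e|^2=R\,\tau(e)^2+\frac{\det(w,e)^2}{D^2R}.
$$
By (11), its area form is $\tau(w)[e,e']$, where $[e,e']=\det(e,e')/D$. So $\Gamma_D$ has covolume $\asymp1$. By (R1), every label with $\det(w,w')\ll Z$ has $|w'|\ll\sqrt R$.

For nonzero $e\in\Gamma_D$, apply (R2) to $se$. Either $|\det(w,e)|>DP^{0.45}$ or $|\tau(e)|>P^{-0.55}/s$. In both cases
$$
|e|\ge P^{-0.06}. \tag{12}
$$
So in a disc of radius $\rho\ll\sqrt R$, a coset of a sublattice of index $n$ in $\Gamma_D$ has
$$
O(\rho^2/n+P^{0.6}) \tag{13}
$$
points. A line meets such a disc in $O(P^{0.6})$ points of $\Gamma_D$.

### 5.2. Row sums

**Lemma 6.** For each $\mathbf x=(S,p,w)\in\mathcal Y$ and each block $i$:

1. $\sum_{\mathbf x'}|\mathbf H_0(\mathbf x,\mathbf x')|\ll\Delta P$ and $\sum_{\mathbf x'}|\mathbf H_1(\mathbf x,\mathbf x')|\ll\Delta PQ^3$.
2. $\sum_{\mathbf x'\in i}|\mathbf H_0(\mathbf x,\mathbf x')|\le1$ and $\sum_{\mathbf x'\in i}|\mathbf H_1(\mathbf x,\mathbf x')|\ll P^{-1/3}$.
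3. If the prime of $i$ is not $p$, then $\sum_{\mathbf x'}\sum_{\mathbf x''\in i}|\mathbf H(\mathbf x,\mathbf x')\mathbf H(\mathbf x',\mathbf x'')|\ll P$.

*Proof.* There are at most $\Delta A$ choices of $(D,s,s')$. A nonzero entry of $\mathbf H_0$ satisfies
$$
\det(w,w')=h(p'S'-pS). \tag{14}
$$

(1) Fix $(D,s,s')$. Equation (14) gives $[w,w']\equiv-hps\pmod{s'}$, and $hps$ is coprime to $s'$. So the solutions $w'\in\Gamma_{Ds'}$, if any, form a coset of index $s'^2$ in $\Gamma_D$. By (13) there are $O(P/A)$ relevant ones, and each determines $p'$.

For $\mathbf H_1$ there are $O(P)$ choices of $w'\in\Gamma_{Ds'}$ and at most $P$ choices of $p'$. Each entry is $O(Q^3/R)$.

(2) Let $(S_1,p',w_1)$ and $(S_2,p',w_2)$ be $\mathbf H_0$-neighbours of $\mathbf x$ in the same block. By (14),
$$
\det(w,w_1)\equiv\det(w,w_2)\equiv-hpS\not\equiv0\pmod{p'}.
$$
The two vectors lie on the same line modulo $p'$, so $w_1\equiv w_2\pmod{p'}$. Write $S_j=Ss_j'/s_j$ and put $e=s_1s_2(w_1-w_2)/p'\in\mathbb Z^2$. Then
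$$
\det(w,e)=hS(s_1's_2-s_2's_1),\qquad\tau(e)\ll A^2/P .
$$
By (R2), $e=0$. Hence $w_1=w_2$, and then $S_1=S_2$ by (14).

For $\mathbf H_1$, the vector $w'$ lies in a sublattice of index $s'p'$ in $\Gamma_D$. By (13) the sum is $O(\Delta AP^{0.6}Q^3/R)=O(P^{-1/3})$.

(3) There are at most $(\Delta A)^2$ choices of $S''$. Given $S''$, the vector $w''$ is primitive and lies in a fixed sublattice of $\mathbb Z^2$ of index $S''p''>Z$. By (11), it lies in the region $|\tau(e)|\ll1$, $|\det(w,e)|\ll Z$, whose ordinary area is $O(Z)$. So there are $O((\Delta A)^2)$ choices of $\mathbf x''$.

Fix one. By part 1, the products with a factor from $\mathbf H_1$ contribute $O(\Delta PQ^6/R)=O(1)$. If both factors come from $\mathbf H_0$, then (14) gives
$$
\det(w-w'',w')=h(p''S''-pS)\ne0 .
$$
So $w'$ lies on a line. For each $(D,s,s')$ there are $O(P^{0.6})$ such $w'$, and each determines $p'$. The total is $O((\Delta A)^3P^{0.6})=O(P)$. ∎

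Write $i\nsim j$ when two blocks have different primes. By Schur's test, Lemma 6 gives
$$
\|\mathbf H\Pi_i\|\ll\sqrt{\Delta P},\qquad\|\Pi_j\mathbf H\Pi_i\|\ll1,\qquad\|\Pi_j\mathbf H^2\Pi_i\|\ll P\quad(i\nsim j). \tag{15}
$$
For the first bound, apply the test to $\mathbf H_0$ and $\mathbf H_1$ separately.

### 5.3. Cancellation in $\mathbf H$

**Lemma 7.** $\|\mathbf H\|\ll P$.

*Proof.* Write $\mathbf H=\sum_D\mathbf H^{(D)}$ according to the value of $D=(S,S')$. Each label is involved in at most $\Delta$ summands. By (8) it suffices to show that $\|\mathbf H^{(D)}\|\ll PQ^{-1/4}$.

Fix any label, with vector $w_0$ and form $\tau$, and put $\sigma(w)=\det(w_0,w)/\tau(w)$. By (11), $|\sigma(w)-\sigma(w')|\asymp|\det(w,w')|$ on $\mathcal Y$. Cutting into windows as in (10), we may restrict $\mathbf H^{(D)}$ to labels whose mutual determinants are $O(Z)$. Use one of these labels to define the local norm. All the vectors then lie in a disc $\mathcal K$ about the origin of radius $\asymp\sqrt R$.

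We may also drop the condition $p\ne p'$ from the definition of the entries. For each $s'$ this adds to a row $O(1)$ entries from $1_{t=0}$ and $O(P)$ entries from $\nu$. So the norm changes by $O(A+Q^3)$.

Let $f,f'$ be test vectors. Put $f_s(\theta)=\big(\sum_pf(Ds,p,w)e(p\theta)\big)_w$, and define $f'_s$ likewise. Let $E_{s,s'}(\theta)$ be the matrix with entries $e(\theta[w,w'])$, for $w\in\Gamma_{Ds}\cap\mathcal K$ and $w'\in\Gamma_{Ds'}\cap\mathcal K$. The bilinear form is at most
$$
\sum_{(s,s')=1}\int_0^1|\hat\kappa(\theta)|\ \|E_{s,s'}(\theta)\|\ \|f_s(hs\theta)\|_2\,\|f'_{s'}(hs'\theta)\|_2\,d\theta. \tag{16}
$$

Let $\mathfrak M$ be the set of $\theta=r/q+\eta$ with $(r,q)=1$, $q\le A^{11}$ and $|\eta|\le A^{11}/R$. These arcs are disjoint. We claim that
$$
\|E_{s,s'}(\theta)\|\ll
\begin{cases}PA^{-4},&\theta\notin\mathfrak M,\\ Pq^{-1/2}(1+R|\eta|)^{-1},&\theta=r/q+\eta\in\mathfrak M.\end{cases} \tag{17}
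$$

Let $\Gamma^*$ be the dual of $\Gamma_{Ds'}$ under $[\cdot,\cdot]$. Since $\Gamma_D$ is self-dual, $\Gamma^*\subset\Gamma_D/s'$. Take a Schwartz function $\Psi\ge1_{\mathcal K}$ whose Fourier transform is $O(R)$ and is supported within $O(R^{-1/2})$ of the origin. By Poisson summation and (12), the sum $\sum_{w'\in\Gamma_{Ds'}}\Psi(w')e(\theta[w,w'])$ is $O(P)$. It vanishes unless $\theta w$ is within $O(R^{-1/2})$ of $\Gamma^*$. Expanding a square therefore gives
$$
\|E_{s,s'}(\theta)\|^2\ll P\mathcal N,\qquad
\mathcal N=\#\{w\in\Gamma_{Ds}\cap2\mathcal K:\ \operatorname{dist}(\theta w,\Gamma^*)\ll R^{-1/2}\}.
$$

*First case of (17).* It suffices to show that $\mathcal N\ge RA^{-9}$ forces $\theta\in\mathfrak M$. Write $w=y_1e_1+y_2e_2$ in a reduced basis of $\Gamma_D$. Then $|y_j|\le Y_j$ with $Y_j\asymp\sqrt R/|e_j|$. We have $Y_1Y_2\asymp R$, and $P^{0.4}\le Y_j\le P^{0.6}$ by (12).

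Each $w$ counted by $\mathcal N$ has $\|s'\theta y_1\|\le\epsilon$, where $\epsilon\asymp Y_1/P$. So this inequality holds for $\gg A^{-9}Y_1$ integers $|y_1|\le Y_1$.

By Dirichlet's theorem, $s'\theta=r_1/q_1+\eta_1$ with $(r_1,q_1)=1$, $q_1\le4Y_1$ and $|\eta_1|\le1/(4q_1Y_1)$. A solution with $q_1\nmid y_1$ has $0<\|r_1y_1/q_1\|\le2\epsilon$, and there are $O(\epsilon Y_1)$ of these. A solution with $q_1\mid y_1$ has $|\eta_1y_1|\le\epsilon$. Hence
$$
A^{-9}Y_1\ll1+\epsilon Y_1+q_1^{-1}\min(Y_1,\epsilon/|\eta_1|).
$$
The first two terms on the right are $o(A^{-9}Y_1)$. So $q_1\ll A^9$ and $\eta_1\ll A^9/P$, and $\theta\in\mathfrak M$.

*Second case of (17).* Let $w$ be counted by $\mathcal N$, with nearby point $\xi\in\Gamma^*$. The vector $rw/q-\xi$ lies in $\Gamma_D/(qs')$ and has length $O(A^{11}R^{-1/2})$. By (12) it is zero. Hence
$$
[w,\Gamma_{Ds'}]\subset q\mathbb Z,\qquad|w|\ll\sqrt R/(1+R|\eta|).
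$$
The lattice $\Gamma_{Ds}$ has squarefree index in $\Gamma_D$, so it contains a primitive vector of $\Gamma_D$. Since $\Gamma_{Ds'}\supset s'\Gamma_D$, the pairing on $\Gamma_{Ds}\times\Gamma_{Ds'}$ takes the value $s'$. Likewise it takes the value $s$, so its values generate $\mathbb Z$. The first condition therefore defines a sublattice of $\Gamma_{Ds}$ whose index is divisible by $q$. Now (13) gives $\mathcal N\ll Pq^{-1}(1+R|\eta|)^{-2}$, which proves (17).

By Parseval and Cauchy–Schwarz, the complement of $\mathfrak M$ contributes $O(PA^{-3}\|f\|_2\|f'\|_2)$ to (16). On $\mathfrak M$, (6) and (17) give $|\hat\kappa|\,\|E_{s,s'}\|\ll PQ^{-1/4}q^{-1/4}$. So it remains to prove
$$
\int_{\mathfrak M}q^{-1/4}\Big(\sum_s\|f_s(hs\theta)\|_2\Big)^2d\theta\ll\|f\|_2^2 .
$$
We have $\sum_{s\in\mathcal S}(q,s)\le A(1+2\omega(q))^J\ll Aq^{1/4}$. By Cauchy–Schwarz the integral is
$$
\ll A\sum_s\int_{\mathfrak M}\frac{\|f_s(hs\theta)\|_2^2}{(q,s)}\,d\theta. \tag{18}
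$$

The numerator has period $1/|hs|$. Consider those translates $\theta+j/(hs)$, with $j\bmod hs$, that lie in $\mathfrak M$. Since $A^{35}<R$, the centres of their arcs are distinct members of one coset of $(hs)^{-1}\mathbb Z/\mathbb Z$. For $d\mid s$, at most $|h|d$ members of this coset have denominator coprime to $s/d$. So the sum of $1/(q,s)$ over these translates is at most $2^J|h|$.

The integral in (18) is therefore $O(s^{-1}\sum_{p,w}|f(Ds,p,w)|^2)$. Since $s>A$, the lemma follows. ∎

### 5.4. The random selection

Write $\langle X\rangle=(\mathbb E\|X\|^\ell)^{1/\ell}$. A maximum over $e^{O(\ell)}$ quantities can be taken outside $\langle\cdot\rangle$ at the cost of a constant factor.

In (19)–(21), $\Pi$ may be the sum of the selected projections over any fixed subset of $\mathcal P$. For a fixed matrix $G$, inequality (3) gives
$$
\langle G\Pi\rangle^2\le\langle G\Pi G^*\rangle\ll\frac{\|G\|^2}P+\ell\max_i\|G\Pi_i\|^2. \tag{19}
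$$
For a fixed Hermitian $G$ we deduce that
$$
\langle\Pi G\Pi\rangle\ll\max_i\|\Pi_iG\Pi_i\|+\frac{\|G\|}P+\sqrt{\frac\ell P}\,\max_i\|G\Pi_i\|+\ell\max_{i\nsim j}\|\Pi_iG\Pi_j\|. \tag{20}
$$

To see this, let $G^\circ$ be $G$ with all entries between labels of the same prime deleted. Then $\|G^\circ\|\le2\|G\|$ and $\|G^\circ\Pi_i\|\le\|G\Pi_i\|$. The first term of (20) bounds $\Pi(G-G^\circ)\Pi$.

Split the primes uniformly at random into two sets, and write $\Pi=\Pi'+\Pi''$ accordingly. Then $\Pi G^\circ\Pi$ is four times the average of $\Pi'G^\circ\Pi''$ over splittings. For a fixed splitting, $\Pi'$ and $\Pi''$ are independent. Conditioning on $\Pi'$ and applying (19) gives
$$
\langle\Pi'G^\circ\Pi''\rangle\ll P^{-1/2}\langle\Pi'G^\circ\rangle+\sqrt\ell\,\max_j\langle\Pi'G^\circ\Pi_j\rangle .
$$
Applying (19) to the adjoints of the matrices on the right proves (20).

First apply (20) to $G=\mathbf H^2$. By (15) and Lemma 7,
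$$
\langle\Pi\mathbf H^2\Pi\rangle\ll\Delta P+P+P\sqrt{\ell\Delta}+\ell P\ll\Delta P. \tag{21}
$$

Now take $\Pi$ over all of $\mathcal P$. The matrix $\mathbf H$ has no entries between labels of the same prime. So the same splitting argument shows that $(\mathbb E\|\Pi\mathbf H\Pi\|^{2\ell})^{1/\ell}$ is at most 16 times the maximum over splittings of
$$
\langle\Pi''G\Pi''\rangle,\qquad G=\mathbf H\Pi'\mathbf H .
$$
Condition on $\Pi'$ and apply (20) to this $G$. The four quantities that appear satisfy the following bounds.

* By (19) applied to $\Pi_i\mathbf H$, and by (15), $\langle\Pi_iG\Pi_i\rangle\ll\Delta+\ell\ll\Delta$.
* By (21), $\langle G\rangle=\langle\Pi'\mathbf H^2\Pi'\rangle\ll\Delta P$.
* Since $G\ge0$, we have $\|G\Pi_i\|^2\le\|G\|\,\|\Pi_iG\Pi_i\|$. Hence $\langle G\Pi_i\rangle\ll\Delta\sqrt P$.
* For $i\nsim j$, each absolute row or column sum of $\Pi_iG\Pi_j$ is at most a sum of independent nonnegative variables, one for each prime. These are $O(1)$ by Lemma 6(2), and their total mean is $O(1)$ by Lemma 6(3). The scalar case of (3) and Schur's test give $\langle\Pi_iG\Pi_j\rangle\ll\ell$.

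Therefore $\langle\Pi''G\Pi''\rangle\ll\Delta+\Delta\sqrt\ell+\ell^2\ll\Delta\sqrt\ell$ by (8). This proves Proposition 5, and with it Theorem 2. ∎

## 6. Proof of Theorem 1

Fix $J\ge7$ and $0<c<(2J-13)/(8J+4)$. Then $c<1/4$ and
$$
\gamma>3+c(J+1). \tag{22}
$$
Let $k\ge J+2$. For parameters satisfying (1), let $\mathcal B$ be the set of products of $k-J-2$ distinct primes in $(2P,z]$. If $k=J+2$, then $\mathcal B=\{1\}$. Put $\sigma=\sum_{b\in\mathcal B}1/b$, so that $\sigma\ge1$ for large $x$. In this section $q$ denotes a prime.

**Proposition 8.** Let $W$ be a fixed smooth function supported in $[1/4,2]$. Uniformly in parameters satisfying (1),
$$
\sum_{r\in\mathcal A\mathcal B}\sum_q\Lambda(\varpi rq-h)\,W\Big(\frac{\varpi rq-h}x\Big)=\Big(\frac{\mathfrak S}\varpi\int W+o(1)\Big)\frac xL\sum_{r\in\mathcal A\mathcal B}\frac1r .
$$

*Proof.* Note that $\sum_r1/r\asymp\sigma|\mathcal A|/R$ and $|\mathcal A|/R\gg L^{-c(J+1)}$. Proper prime powers contribute $O(x^{1/2}L)$, so we may replace $\Lambda$ by $\Lambda1_{\rm rough}$.

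Put $U=x^{1/9}$. For $n>U$, Vaughan's identity gives $\Lambda1_{\rm rough}=\Lambda^\sharp+\Lambda^\flat$, where
$$
\Lambda^\sharp=1_{\rm rough}\cdot(\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le U}*1),\qquad
\Lambda^\flat=1_{\rm rough}\cdot(\mu_{>U}*\Lambda_{>U}*1).
$$

*The contribution of $\Lambda^\flat$.* Decompose dyadically and separate variables in $W$ by Mellin inversion, truncating at $|u|\le x$. We obtain $O(L)$ pieces $L\cdot(\alpha*\beta)$, integrated over $u$ against a measure of bounded mass. Here
$$
\alpha_m=\mu(m)m^{iu},\qquad\beta_n=L^{-1}(\Lambda_{>U}*1)(n)\,n^{iu}
$$
on rough $m\sim M$ and $n\sim N$, with $M,N\ge U$ and $x/16\le MN\le2x$.

Condition (2) follows from (5). The upper bound sieve gives $\|\alpha\|_2^2\|\beta\|_2^2\ll x/(\log z)^2=xL^{-2+o(1)}$.

The numbers $d=\varpi bq\asymp x/R$ are distinct, and there are $O(\sigma x/(RL))$ of them. By Cauchy–Schwarz in $d$ and Theorem 2, the contribution of $\Lambda^\flat$ is
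$$
\ll L^2\Big(\frac{\sigma x}{RL}\Big)^{1/2}\big(|\mathcal A|\,xL^{-\gamma-2+o(1)}\big)^{1/2}
\ll\frac xL\cdot\frac{\sigma|\mathcal A|}R\cdot L^{(3+c(J+1)-\gamma)/2+o(1)} .
$$
This is acceptable by (22).

*The contribution of $\Lambda^\sharp$.* We can write $\Lambda^\sharp(n)=1_{\rm rough}(n)\sum_{m\mid n}(\lambda_m\log n+\lambda'_m)$, where $\lambda_m,\lambda_m'\ll L$ are supported on rough $m\le U^2$. Fix $r\in\mathcal A\mathcal B$ and put
$$
\Theta(y)=\sum_m\frac{\lambda_m\log y+\lambda'_m}m,\qquad W_r(y)=\frac{W(y/x)}{\log((y+h)/\varpi r)} .
$$
Note that $r=x^{o(1)}$, that $(\varpi r,h)=1$, and that $\varpi rh$ is even and has no prime factor above $z$.

For each $m$, sift the numbers $\varpi rq-h$ divisible by $m$ by the primes up to $z$. Use the fundamental lemma at level $x^{1/9}$. Its relative error is $O(\exp(-(\log L)^2/9))$. All moduli are at most $x^{1/3}$, so the Bombieri–Vinogradov theorem controls the remainders. Since $\varphi(m)=m(1+O(L/z))$, we get
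$$
\sum_q\Lambda^\sharp(\varpi rq-h)\,W\Big(\frac{\varpi rq-h}x\Big)=\frac{V_r}{\varpi r}\int W_r\Theta+O_B\Big(\frac x{rL^B}\Big),\qquad
V_r=\prod_{\substack{p\le z\\p\nmid\varpi rh}}\Big(1-\frac1{p-1}\Big).
$$
The same sieve applied to all integers gives
$$
\sum_n\Lambda^\sharp(n)W_r(n)=V_0\int W_r\Theta+O_B(xL^{-B}),\qquad V_0=\prod_{p\le z}\Big(1-\frac1p\Big).
$$
By (5) and partial summation, $\sum_n\Lambda^\flat(n)W_r(n)\ll_BxL^{-B}$. So by the prime number theorem, the left side of the last display equals $\int W_r+O_B(xL^{-B})$.

Finally, $\int W_r=(\int W+o(1))x/L$. Also $V_r/V_0=\mathfrak S+o(1)$, because $r$ has boundedly many prime factors and all exceed $P_1$. Summing over $r$ proves the proposition. ∎

### Conclusion

It suffices to count primes in $(x/2,x]$ and then sum dyadically. Write $p+h=\varpi rq$, where $q$ is the largest prime factor and $r=p_1\cdots p_{k-1}$ with $p_1<\dots<p_{k-1}$.

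Let $P_1,\dots,P_J,P$ be the powers of 2 with $p_j\sim P_j$ for $j\le J$ and $p_{J+1}\sim P$. Call $r$ *good* if these satisfy (1) and all remaining $p_j$ lie in $(2P,z]$. The good $r$ form a disjoint union of sets $\mathcal A\mathcal B$.

Choose $k-1$ primes up to $x$ independently, with probability proportional to $1/p$. By Mertens' theorem, the values $\log\log p/\log L$ converge in law to independent uniform variables on $[0,1]$. Outside an event of probability $o(1)$, the product is good exactly when at least $J+1$ of these values are below $c$. Hence
$$
\sum_{r\text{ good}}\frac1r=(\vartheta+o(1))\frac{(\log L)^{k-1}}{(k-1)!},\qquad
\vartheta=\sum_{j=J+1}^{k-1}\binom{k-1}jc^j(1-c)^{k-1-j}.
$$
Likewise, the sum of $1/\varphi(r)$ over the other $r$ is at most $(1-\vartheta+o(1))(\log L)^{k-1}/(k-1)!$.

Apply Proposition 8 with $W$ approximating the indicator of $(1/2,1]$ from above and below. The number of primes in $(x/2,x]$ with good $r$ is $(\vartheta+o(1))\mathcal M_k(x)/2$.

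For any $r$ we have $r\le(2x)^{1-1/k}$. So the upper bound sieve shows that the number of $q$ for which $\varpi rq-h$ is a prime in $(x/2,x]$ is at most $C_hk^2x/(\varphi(r)L^2)$, where $C_h$ depends only on $h$. Summing over the $r$ that are not good, we obtain
$$
\vartheta\le\liminf_{x\to\infty}\frac{\pi_k(x)}{\mathcal M_k(x)}\le\limsup_{x\to\infty}\frac{\pi_k(x)}{\mathcal M_k(x)}\le\vartheta+C'_hk^2(1-\vartheta).
$$
For $k<J+2$ this holds with $\vartheta=0$, by the upper bound sieve alone.

Take $J=7$ and $c=1/61$. Then $\vartheta>0$ for every $k\ge9$, which proves part 1.

Take $J=35$ and $c=1/5$, which is allowed because $1/5<57/284$. Then $k^2(1-\vartheta)\ll k^{37}(4/5)^k\ll e^{-k/5}$ with absolute constants, which proves part 2. ∎
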